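\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{examp}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Scal}{\operatorname{Scal}}

\begin{document}

\title{One cannot hear the shape of a Delzant polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}


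\begin{abstract}
The spectrum of a Delzant polytope is the spectrum of the Laplacian of the
canonical K\"ahler metric of its toric manifold, acting on invariant functions.
Abreu asked in 2000 whether it determines the polytope. We show that it does
not. In every large dimension $n$ there are exponentially many reflexive Delzant
polytopes with the same spectrum, whose toric manifolds have pairwise
non-isomorphic real cohomology rings. These manifolds are K\"ahler-Einstein, and
their Einstein metrics also have a common invariant spectrum. The proof converts
algebraic relations between theta functions into equalities of spectra. The same
method gives simply connected projective manifolds, with K\"ahler metrics of
constant scalar curvature, that have the same full Laplace spectrum and different
homotopy types.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $P\subset\R^n$ be a Delzant polytope, defined by inequalities $F_r\geq0$,
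one for each facet, where the $F_r$ are affine functions with primitive integral
differentials. Two objects are attached to $P$ without any further choice:
\begin{itemize}
\item[(i)] a {\bf K\"ahler toric manifold} $M_P$, whose metric is given in
symplectic coordinates by the Hessian $[g_{jk}]$ of Guillemin's
potential~\cite{gui}
$$g_P=\frac12\sum_r F_r\log F_r\,;$$
\item[(ii)] a {\bf spectrum} $0=\la_0<\la_1(P)\leq\la_2(P)\leq\cdots$, that of
the operator $-\sum\p_j\,g^{jk}\p_k$ on $C^\infty(P)$, which is the Laplacian
of $M_P$ on torus-invariant functions.
\end{itemize}
In~\cite[\S3.2]{abr} Abreu asked whether one can hear the shape of a Delzant
polytope, that is, whether the numbers $\la_j(P)$ determine $P$ up to
translations and unimodular transformations.

The answers obtained since then have been positive, and they use more data.
Dryden, Guillemin and Sena-Dias~\cite{dgs1,dgs2} work with the equivariant
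spectrum, which records the weights of the torus on every eigenspace. They
recover, up to a finite ambiguity, generic toric orbifolds and (using also the
spectrum of the real locus) generic Delzant polygons. Charles, Pelayo and
V\~u Ng\d{o}c~\cite{cpv} recover $P$ from the semiclassical joint spectrum of a
quantization of the moment map. For the question as it was asked, we know of no
earlier answer, apart from the remark that $P$ and its image under any element of
$GL(n,\Z)$ have the same spectrum.

We prove here that
\begin{center}
{\bf the spectrum of $P$ does not even determine the homotopy type of $M_P$.}
\end{center}
More precisely, there is a constant $c>0$ such that in every large dimension $n$
we obtain:
\begin{itemize}
\item[-] at least $2^{cn}$ reflexive Delzant polytopes with the same spectrum,
no two of them affinely equivalent, whose toric manifolds have pairwise
non-isomorphic real cohomology rings (Theorem~\ref{th:polytopes});
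\item[-] on these same manifolds, K\"ahler-Einstein metrics with a common
invariant spectrum (Theorem~\ref{th:KE});
\item[-] at least $2^{cn}$ simply connected projective manifolds of different
homotopy types, with K\"ahler metrics of constant scalar curvature whose
Laplacians have the same spectrum on {\bf all} functions
(Theorem~\ref{th:full}).
\end{itemize}
The manifolds in the last item are not toric. They are bundles with toric fibre
over products of Grassmannians. Simply connected isospectral manifolds were first
found by Schueth~\cite{sch}, and ones of different homotopy types by An, Yu and
Yu~\cite{ayy}. We know of no earlier simply connected K\"ahler examples.

The construction has two independent halves. In section~\ref{sec:bundles} we
consider a bundle of projective spaces over a product of $d$ ``blocks''.
Separation of variables shows that its spectrum depends {\bf multilinearly} on
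the spectra of the blocks. We arrange that even permutations of the blocks are
symmetries of the bundle, while odd ones change its topology. If the spectra of
the blocks satisfy any linear relation, then the odd permutations cannot be heard
either. In section~\ref{sec:applications} we produce such relations by counting.
The heat traces of all odd-dimensional reflexive simplices lie in a field of
transcendence degree at most four, and a similar phenomenon occurs for
Grassmannians. The cohomology rings are compared in the Appendix.

Several ingredients are borrowed. The metrics come from the generalized Calabi
construction, in the form given by Apostolov, Calderbank, Gauduchon and
T{\o}nnesen-Friedman~\cite{acgt}. The use of modular forms to force spectra to
agree goes back to Milnor~\cite{mil}. The idea of forcing an algebraic relation
by counting, and then converting it into an equality of multiplicities, has a
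precedent in the examples of Larsen and Pink~\cite{lp} of groups with the same
dimension data.

\section{Projective bundles and their spectra}\label{sec:bundles}

In this section we describe the manifolds, compute their spectra, and give a
criterion for isospectrality. Dimensions of complex manifolds are complex
dimensions, spectra are counted with multiplicity, and $\N=\{0,1,2,\dots\}$. A
{\bf potential} on a Delzant polytope is a function on its interior that defines
a smooth toric K\"ahler metric, as in~\cite[Theorem 2.8]{abr}.

\subsection{Definition and toric examples}\label{ssec:def}

Fix $D\geq3$ and consider the simplex
$$Q=\Big\{x\in\R^D:\ \sum_i x_i=0,\ x_i\geq-1\Big\}.$$
It is Delzant for the lattice $\Lambda=\{\al\in\Z^D:\sum\al_i=0\}$. Its toric
manifold is $\CP^{D-1}$, with a torus $\T$ whose weight lattice is $\Lambda$.
Each $a\in\Z^D$ defines a homomorphism $S^1\to\T$. Permutations of the
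coordinates act on $Q$, $\T$ and $\CP^{D-1}$.

On a complex Grassmannian $X$, possibly a projective space, let $h=c_1(\Oo(1))$
be the positive generator of $H^2(X,\Z)$. Let $g_X$ be the symmetric K\"ahler
metric whose K\"ahler form $\om_X$ lies in $2\pi h$.

\begin{defn}\label{def:factor}
A {\bf factor} is a triple $(X,a,b)$, with $X$ a Grassmannian, $a\in\Z^D$ and
$b>0$, such that
$$\ell(x)=1+\langle a,x\rangle/b$$
is strictly positive on $Q$.
\end{defn}

Take finitely many factors $(X_j,a_j,b_j)$, $j\in J$. Write $n_j=\dim X_j$,
$a_j=(a_{ij})_{i}$ and
$$w=\prod_j\ell_j^{\,n_j}.$$
Over $\prod X_j$ there is a principal $\T$-bundle $Y$ with a connection $\theta$
such that $d\theta=\sum a_j\otimes\om_{X_j}$. It is induced by the $a_j$ from the
circle bundles of the $\Oo(1)$'s. Put
$$M=Y\times_\T\CP^{D-1}.$$
For a potential $u$ on $Q$, with Hessian $U$, the expression
\begin{equation}\label{metric}
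\sum_j b_j\ell_j(x)\,g_{X_j}+U(dx,dx)+U^{-1}(\theta,\theta)
\end{equation}
is a smooth K\"ahler metric on $M$, with Riemannian scalar curvature
\begin{equation}\label{scalar}
\Scal=\sum_j\frac{\Scal(g_{X_j})}{b_j\ell_j}
-\frac1w\sum_{k,l}\p_k\p_l\big(w\,U^{kl}\big),
\end{equation}
the derivatives being taken in linear coordinates on $Q$ (see~\cite{acgt}).

The manifold $M$ is the projectivization of a sum of $D$ line bundles, so it is
projective and simply connected. The subring of $H^*(M,\R)$ generated by $H^2$ is
\begin{equation}\label{ring}
A[\xi]\Big/\prod_{i=1}^D\Big(\xi-\sum_j a_{ij}h_j\Big),\qquad
A=\R[h_j:j\in J]\big/\big(h_j^{\,n_j+1}\big).
\end{equation}

When all the $X_j$ are projective spaces, $M$ is toric. We treat this case
directly on the polytope.

\begin{examp}[Simplex]\label{ex:simplex}
Let $\Sigma_m=\{\eta\in\R^m:\eta_k\geq0,\ \sum\eta_k\leq m+1\}$. Its $m+1$ facet
functions add up to $m+1$, and all equal $1$ at $\one=(1,\dots,1)$. The inverse
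Hessian of Guillemin's potential is
$$g^{kl}=2\Big(\delta_{kl}\,\eta_k-\frac{\eta_k\eta_l}{m+1}\Big).$$
Hence the Laplacian preserves the polynomials of degree at most $k$, and it acts
on their leading terms as multiplication by $2k(k+m)/(m+1)$. Polynomials are
dense, so the heat trace of $\Sigma_m$ is
\begin{equation}\label{Zsimplex}
Z_m(t)=\sum_{k\geq0}\binom{k+m-1}{m-1}e^{-2tk(k+m)/(m+1)}.
\end{equation}
\end{examp}

\begin{examp}[Simplices over a simplex]\label{ex:polytope}
Suppose $X_j=\CP^{n_j}$ and $b_j=n_j+1$ for all $j$. Let
$$P=\big\{(x,(y^j)_{j\in J}):\ x\in Q,\ y^j\in\ell_j(x)\,\Sigma_{n_j}\big\}.$$
Its facet functions are
$$1+x_i,\qquad y^j_k,\qquad n_j+1+\langle a_j,x\rangle-\sum_k y^j_k\,.$$
The substitution $\eta^j=y^j/\ell_j(x)$ is a diffeomorphism of $P$ onto
$Q\times\prod\Sigma_{n_j}$. At each vertex the normals form a block triangular
integer matrix with unimodular diagonal blocks, so $P$ is Delzant. All facet
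functions equal $1$ at the lattice point $(0,\one)$, so $P$ is reflexive and
$M_P$ is Fano. The usual presentation of the cohomology of a toric
manifold~\cite{dan} shows that $H^*(M_P,\R)$ is the ring~(\ref{ring}).

Let $g_j$ be Guillemin's potential on $\Sigma_{n_j}$ and $G_j$ its Hessian. We
will use potentials on $P$ of the form
\begin{equation}\label{ansatz}
g=u(x)+\sum_j\ell_j(x)\,g_j(\eta^j).
\end{equation}
Here $u$ is automatically a potential on $Q$, since up to an affine function it
is the restriction of $g$ to the face $y=0$. The facet functions of $P$ belonging
to the $j$-th factor are $\ell_j$ times those of $\Sigma_{n_j}$. Therefore $g_P$
is of the form~(\ref{ansatz}), with
\begin{equation}\label{ucan}
u=g_Q+\frac12\sum_j(n_j+1)\,\ell_j\log\ell_j\,.
\end{equation}
Differentiating~(\ref{ansatz}) twice in the affine coordinates $(x,y)$, and using
$dy^j-\eta^jd\ell_j=\ell_j\,d\eta^j$, we get
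\begin{equation}\label{warped}
\Hess g=U(dx,dx)+\sum_j\ell_j\,G_j(d\eta^j,d\eta^j),\qquad
dx\,dy=w\,dx\,d\eta\,.
\end{equation}
\end{examp}

\subsection{Separation of variables}\label{ssec:separation}

Give $\CP^{D-1}$ the toric metric with potential $u$. Let $\Dd$ be the weighted
Laplacian associated with the quadratic form $\int|d\psi|^2\,w\,d\mathrm{vol}$ in
$L^2(w\,d\mathrm{vol})$. It is elliptic with smooth coefficients, and it commutes
with $\T$. Denote by $\Dd_\al$ its restriction to functions of weight
$\al\in\Lambda$.

\begin{prop}\label{prop:separation}\
\begin{itemize}
\item[(a)] The invariant spectrum of the toric metric with
potential~(\ref{ansatz}) is the union of the spectra of the operators
$$\Dd_0+\sum_j\frac{\la_j}{\ell_j}\,,$$
where each $\la_j$ runs over the spectrum of $\Sigma_{n_j}$.
\item[(b)] The spectrum of the metric~(\ref{metric}) on all functions is the
union of the spectra of the operators
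$$\Dd_\al+\sum_j\frac{\la_j}{b_j\ell_j}\,,$$
where $\al$ runs over $\Lambda$ and each $\la_j$ runs over the spectrum of the
connection Laplacian $\nabla^*\nabla$ on $\Oo(\langle a_j,\al\rangle)\to X_j$.
\end{itemize}
\end{prop}

\begin{proof}
(a) By~(\ref{warped}), the Dirichlet form on invariant functions is
$$\int\Big(U^{-1}(\p_x\Psi)+\sum_j\ell_j^{-1}G_j^{-1}(\p_{\eta^j}\Psi)\Big)
\,w\,dx\,d\eta\quad\text{in }L^2(w\,dx\,d\eta).$$
So the Laplacian is $\Dd_0+\sum\ell_j^{-1}\Delta_j$, with $\Delta_j$ the
Laplacian of $\Sigma_{n_j}$. Take eigenfunctions $\phi_j$ of $\Delta_j$ with
eigenvalues $\la_j$, and an eigenfunction $\psi$ of the operator in the
statement. The products $\psi(x)\prod\phi_j(\eta^j)$ are smooth eigenfunctions on
$P$, and they form a complete system.

(b) Functions on $M$ are $\T$-invariant functions on $Y\times\CP^{D-1}$. They
decompose into products of a function of weight $\al$ on $\CP^{D-1}$ and a
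function of the opposite weight on $Y$. The latter is a section of the exterior
tensor product of the bundles $\Oo(\pm\langle a_j,\al\rangle)$. The sign is
irrelevant, by complex conjugation. The volume form of~(\ref{metric}) is a
constant times $w$ times the product of the volume forms of base and fibre.
Moreover $|d\Psi|^2$ is the sum of the fibre term and of the terms
$(b_j\ell_j)^{-1}|\nabla^{X_j}\Psi|^2$. So on the $\al$-component the Laplacian
is $\Dd_\al+\sum(b_j\ell_j)^{-1}(\nabla^{X_j})^*\nabla^{X_j}$, and we conclude as
in (a).
\end{proof}

\subsection{From linear relations to isospectrality}\label{ssec:criterion}

Suppose we are given a finite list of Grassmannians, called {\bf bricks}, whose
dimensions are distinct and at least $3$. Suppose we are also given $d\geq3$
distinct products of bricks $B_1,\dots,B_d$, called {\bf blocks}, all of the same
dimension $\nu$. A brick may occur several times in a block, and the order of the
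bricks is ignored.

Let $r\geq3$ and $D=rd$. We index the coordinates of $\R^D$ by the set of
{\bf slots}
$$I=\Z/r\times\{1,\dots,d\},$$
viewed as $r$ rows of length $d$, and we write $\ee_i$, $i\in I$, for the
standard basis. Let $\Ga=(\mathfrak A_d)^r\rtimes\Z/r$ be the group generated by
the even permutations of each row and the cyclic shift of the rows. It is
transitive on $I$, and it permutes the $r\,d!/2$ vectors
\begin{equation}\label{markers}
a_{\rho,\ga}=\sum_{k=1}^d k^2\,\ee_{(\rho,\ga(k))}
+(d+1)^2\sum_{k=1}^d\ee_{(\rho+1,k)}\,,\qquad\rho\in\Z/r,\ \ga\in\mathfrak A_d\,.
\end{equation}
We call these vectors {\bf markers}. Their role is to break every symmetry
outside $\Ga$.

Fix an integer $\kappa$ larger than the dimension of every brick and larger than
the sum of the entries of a marker. It can be chosen independently of $r$, and we
assume $D\geq\kappa+2$. Fix also $f\in\N$.

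A {\bf filling} is a map $\varphi:I\to\{1,\dots,d\}$. We attach to it the
following factors:
\begin{itemize}
\item[(1)] for each slot $i$, the bricks of the block $B_{\varphi(i)}$, each with
a vector $a$ that is a positive multiple of $\ee_i$;
\item[(2)] for each marker $a$, one copy of $\CP^\kappa$ with vector $a$;
\item[(3)] $f$ copies of $\CP^1$ with vector $a=0$.
\end{itemize}
The remaining constants are chosen in one of two ways.

\smallskip
\noindent{\bf Toric setting.} The bricks are projective spaces of odd dimension.
Every factor has $b_j=n_j+1$, and a brick $\CP^m$ in slot $i$ has
$a=\frac{m+1}2\ee_i$. All bricks in slot $i$ then have $\ell=1+x_i/2$. Let
$P_\varphi$ be the polytope of Example~\ref{ex:polytope} and $M_\varphi$ its
toric manifold. For a block $B$, let $\mu_B(\la)$ be the multiplicity of $\la$ in
the spectrum of the corresponding product of simplices $\Sigma_m$.

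\smallskip
\noindent{\bf General setting.} All $b_j$ equal one number $b>\kappa$, and a
brick in slot $i$ has $a=\ee_i$, so that $\ell=1+x_i/b$. Let $M_\varphi$ be the
bundle of \S\ref{ssec:def}. For a block $B$ and $k\in\Z$, let $\mu_B(k,\la)$ be
the multiplicity of $\la$ in the spectrum of $\nabla^*\nabla$ on
$\Oo(k,\dots,k)\to B$.

\smallskip
In both settings the $\ell_j$ are positive on $Q$, by the choice of $\kappa$. The
weight $w$ is $\Ga$-invariant and independent of $\varphi$, because the blocks
have equal dimensions. Finally,
\begin{equation}\label{dimension}
\dim M_\varphi=Cr-1+f,\qquad C=d(1+\nu)+\kappa\,d!/2\,.
\end{equation}

We call a filling {\bf regular} if its restriction to each row is a permutation
of $\{1,\dots,d\}$. The signs of these permutations form its {\bf sign sequence},
an element of $\{\pm1\}^{\Z/r}$.

\begin{theorem}\label{th:criterion}
Suppose that the functions $\mu_{B_1},\dots,\mu_{B_d}$ are linearly dependent,
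and let $u$ be a $\Ga$-invariant potential on $Q$.
\begin{itemize}
\item[(a)] In the toric setting, suppose that~(\ref{ansatz}) is a potential on
$P_\varphi$ for every filling $\varphi$. Then its invariant spectrum is the same
for all regular fillings.
\item[(b)] In the general setting, the spectrum of the metric~(\ref{metric}) on
$M_\varphi$ is the same for all regular fillings.
\end{itemize}
\end{theorem}

\begin{proof}
Fix a real number $E$. All bricks in slot $i$ have the same function $\ell$.
Hence the operators of Proposition~\ref{prop:separation} depend on their
eigenvalues only through the sum, which we call $\la_i$. Put $\sigma_i=\la_i$ in
case (a) and $\sigma_i=(\al_i,\la_i)$ in case (b). The number of ways in which
the bricks in slot $i$ produce $\sigma_i$ is $\mu_{B_{\varphi(i)}}(\sigma_i)$. So
the multiplicity of $E$ for the filling $\varphi$ is
\begin{equation}\label{multilinear}
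\sum_{\sigma=(\sigma_i)_{i\in I}}K(\sigma)
\prod_{i\in I}\mu_{B_{\varphi(i)}}(\sigma_i).
\end{equation}
Here $K(\sigma)$ is the multiplicity of $E$ for the separated operator, summed
over the eigenvalues of the factors of types (2) and (3). In case (b) we set
$K(\sigma)=0$ unless $\sum\al_i=0$.

The function $K$ does not depend on $\varphi$. It is also $\Ga$-invariant.
Indeed, an element $\ga\in\Ga$ acts on $\CP^{D-1}$ by an isometry that preserves
$w$ and takes weight $\al$ to weight $\ga\al$. It permutes the functions $\ell$
of the slots and those of the markers, and
$\langle\ga a,\ga\al\rangle=\langle a,\al\rangle$ for every marker $a$.

For every filling, regular or not, (\ref{multilinear}) is a sum of non-negative
integers equal to the multiplicity of an eigenvalue on a closed manifold. So it
has only finitely many non-zero terms. It therefore defines a $\Ga$-invariant
multilinear form $\Phi$ on $V^I$, where $V$ is the span of
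$\mu_{B_1},\dots,\mu_{B_d}$.

Let the symmetric group $\mathfrak S_d$ act on the arguments in one row, and let
$\tau$ be a transposition. Since $\dim V<d$, every alternating form in $d$
vectors of $V$ vanishes. Since $\Phi$ is invariant under $\mathfrak A_d$, this
gives
$$0=\sum_{\pi\in\mathfrak S_d}\operatorname{sgn}(\pi)\,\pi\Phi
=\frac{d!}2\,(\Phi-\tau\Phi).$$
Thus $\Phi$ is invariant under all permutations of each row,
and~(\ref{multilinear}) is the same for all regular fillings.
\end{proof}

The topology, on the other hand, remembers the signs. The following is proved in
the Appendix.

\begin{prop}\label{prop:rings}
In either setting, let $\varphi$ and $\varphi'$ be regular fillings such that
$H^*(M_\varphi,\R)$ and $H^*(M_{\varphi'},\R)$ are isomorphic graded
$\R$-algebras. Then their sign sequences differ by a cyclic shift.
\end{prop}

Regular fillings thus give at least $2^r/r$ different cohomology rings.
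By~(\ref{dimension}), every large $n$ is the dimension of $M_\varphi$ for some
$r$ and some $0\leq f<C$. So for $c=1/(2C)$ and all large $n$,
\begin{equation}\label{count}
\text{\it regular fillings give at least $2^{cn}$ cohomology rings in
dimension $n$.}
\end{equation}

\section{Applications and some open problems}\label{sec:applications}

To apply Theorem~\ref{th:criterion} we need linearly dependent blocks that share
their dimension and one further additive invariant. Heat traces are
multiplicative, so the following lemma reduces this to a bound on a transcendence
degree. We write $z^v=\prod z_k^{v_k}$.

\begin{lemma}\label{lem:relation}
Let $z_1,\dots,z_s$ be non-zero elements of a field of transcendence degree at
most $\delta$ over $\C$, and let $W:\Z^s\to\Z^2$ be linear. If $s>\delta+2$,
there are $d\geq3$ distinct vectors $v^1,\dots,v^d\in\N^s$, with the same image
under $W$, such that $z^{v^1},\dots,z^{v^d}$ are linearly dependent over $\C$.
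\end{lemma}

\begin{proof}
The kernel of $W$ contains $\delta+1$ linearly independent vectors. The
corresponding Laurent monomials in $z$ satisfy a non-trivial polynomial equation.
This equation is a linear relation among the $z^v$, for finitely many distinct
$v\in\ker W$. Enlarge this set of vectors inside $\ker W$, if necessary, so that
it has at least three elements. Then translate it by a large multiple of
$(1,\dots,1)$.
\end{proof}

\subsection{Isospectral Delzant polytopes}\label{ssec:polytopes}

\begin{lemma}\label{lem:theta}
The heat traces $Z_m$ of~(\ref{Zsimplex}), for all odd $m$, lie in one field of
transcendence degree at most $4$ over $\C$.
\end{lemma}

\begin{proof}
Let $E_2,E_4,E_6$ be the Eisenstein series, evaluated at $\tau=it/\pi$. Let
$\mathbb F$ be the field of meromorphic functions on $\{\operatorname{Re}t>0\}$
that are algebraic over $\C(e^t,E_2,E_4,E_6)$. By Ramanujan's identities the ring
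$\C[E_2,E_4,E_6]$ is closed under differentiation, and hence so is $\mathbb F$.
(See~\cite{zag} for the classical facts on modular forms used here.) Consider
$$\vartheta(t)=\sum_{s\in\frac12+\N}e^{-ts^2}=\tfrac12\,\theta_2(\tau).$$
The eighth power of Jacobi's function $\theta_2$ is a modular form of weight $4$
for $\Ga(2)$. So for every rational $\beta>0$, the function
$\vartheta(\beta t)^8$ is a modular form of weight $4$ for a subgroup of finite
index in $SL(2,\Z)$. The elementary symmetric functions of its finitely many
translates are modular forms for $SL(2,\Z)$, hence polynomials in $E_4$ and
$E_6$. Therefore $\vartheta(\beta t)$ and all its derivatives lie in $\mathbb F$.

Now let $m$ be odd, and put $s=k+m/2$ in~(\ref{Zsimplex}). Then
$k(k+m)=s^2-m^2/4$, and
$$\binom{k+m-1}{m-1}=\frac1{(m-1)!}\prod_{l=1}^{(m-1)/2}
\Big(s^2-\big(l-\tfrac12\big)^2\Big)=:p_m(s^2).$$
This vanishes at $s=\frac12,\dots,\frac m2-1$, so the sum may be extended to all
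$s\in\frac12+\N$. With $\beta=2/(m+1)$ we obtain
$$Z_m(t)=e^{\beta m^2t/4}\;p_m\Big(-\frac1\beta\frac d{dt}\Big)\,
\vartheta(\beta t)\ \in\ \mathbb F\,.\qedhere$$
\end{proof}

\begin{theorem}\label{th:polytopes}
There is $c>0$ such that, for every sufficiently large $n$, there are at least
$2^{cn}$ reflexive Delzant polytopes $P\subset\R^n$ with the following properties.
\begin{itemize}
\item[(i)] They all have the same spectrum $\{\la_j(P)\}_{j\geq0}$.
\item[(ii)] The graded algebras $H^*(M_P,\R)$ are pairwise non-isomorphic.
\end{itemize}
In particular, no two of the manifolds $M_P$ are homotopy equivalent, and no two
of the polytopes are related by an affine transformation of $\R^n$.
\end{theorem}

\begin{proof}
We use the toric setting, with the seven bricks $\CP^3,\CP^5,\dots,\CP^{15}$.
Apply Lemma~\ref{lem:relation} to $Z_3,Z_5,\dots,Z_{15}$, with $\delta=4$ and
with $W$ assigning the pair $(m,m+1)$ to the brick $\CP^m$. We obtain distinct
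blocks $B_1,\dots,B_d$ that have the same dimension, the same value of
$\sum(m+1)$ over their bricks, and linearly dependent heat traces
$\sum_\la\mu_B(\la)e^{-t\la}$. A Dirichlet series determines its coefficients, so
the functions $\mu_{B_k}$ are linearly dependent.

Because $\sum(m+1)$ is the same for all blocks, the function $u$ in~(\ref{ucan})
is $\Ga$-invariant and independent of the filling. By
Theorem~\ref{th:criterion}(a), the polytopes $P_\varphi$ of all regular fillings
have the same spectrum. Now~(\ref{count}) gives (i) and (ii).

Affinely equivalent Delzant polytopes have linearly isomorphic normal fans. Their
real cohomology rings are then isomorphic, by rescaling the generators in the
presentation of~\cite{dan}. This proves the last assertion.
\end{proof}

\subsection{K\"ahler-Einstein metrics}\label{ssec:KE}

One might suspect that Theorem~\ref{th:polytopes} reflects a defect of
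Guillemin's metric, and that a metric singled out by its curvature would do
better. It does not.

\begin{theorem}\label{th:KE}
The toric Fano manifolds constructed for Theorem~\ref{th:polytopes} admit toric
K\"ahler-Einstein metrics, in the K\"ahler classes defined by their polytopes.
In each dimension, these metrics all have the same invariant spectrum.
\end{theorem}

We use two known results. Let $R\subset\R^N$ be a convex polytope, $z_0$ an
interior point and $v$ a smooth positive function on $R$. Consider the equation
\begin{equation}\label{MA}
\log\det\Hess g-\log v=2\big(\langle z-z_0,\nabla g\rangle-g\big)+\text{constant},
\end{equation}
for smooth convex functions $g$ on the interior of $R$ whose gradient is a
diffeomorphism onto $\R^N$.
\begin{itemize}
\item[-] Equation~(\ref{MA}) has a solution if and only if $z_0$ is the
barycentre of $v\,dz$, and the solution is unique up to affine functions. This is
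the Legendre transform of a theorem of Berman and
Berndtsson~\cite[Theorem 1.1]{bb}.
\item[-] If $R$ is a reflexive Delzant polytope whose interior lattice point
$z_0$ is its barycentre, then $M_R$ has a toric K\"ahler-Einstein metric, by Wang
and Zhu~\cite{wz}. Its potential solves~(\ref{MA}) with $v=1$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{th:KE}]
The group $\Ga$ preserves $w$ and is transitive on the coordinates, so $w\,dx$
has barycentre $0\in Q$. Let $u$ solve~(\ref{MA}) on $Q$, with $z_0=0$ and $v=w$.
By uniqueness, its average over $\Ga$ differs from it by an affine function. So
we may take $u$ to be $\Ga$-invariant. It does not depend on the filling.

For any filling $\varphi$, define $g$ on $P_\varphi$ by~(\ref{ansatz}), and put
$z=(x,y)$ and $z_0=(0,\one)$. We have
$$\p_{y^j}g=\nabla g_j(\eta^j),\qquad
\p_xg=\nabla u+\sum_j\big(g_j-\langle\eta^j,\nabla g_j\rangle\big)\nabla\ell_j\,.$$
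Hence $\nabla g$ is a diffeomorphism onto the whole space, and
$$\langle z-z_0,\nabla g\rangle-g=\langle x,\nabla u\rangle-u
+\sum_j\big(\langle\eta^j-\one,\nabla g_j\rangle-g_j\big).$$
By~(\ref{warped}), $g$ is convex and
$$\log\det\Hess g=\log\det U-\log w+\sum_j\log\det G_j\,.$$
Each $g_j$ solves~(\ref{MA}) on $\Sigma_{n_j}$ with centre $\one$ and $v=1$,
since both sides equal $-\sum\log F_r$ up to a constant. So $g$
solves~(\ref{MA}) on $P_\varphi$ with $v=1$.

By the two results above, $z_0$ is the barycentre of $P_\varphi$, the manifold
$M_\varphi$ has a toric K\"ahler-Einstein metric, and $g$ is a potential of that
metric. Theorem~\ref{th:criterion}(a) now applies.
\end{proof}

\subsection{Isospectral K\"ahler manifolds of constant scalar curvature}
\label{ssec:full}

For the spectrum on all functions we need one relation that holds simultaneously
for all the bundles $\Oo(k)$. Modular forms no longer help. Instead we use the
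fact that Grassmannians come in a two-parameter family, while their heat traces
are built from a one-parameter family of functions.

Let $X_{p,q}=U(p+q)/U(p)\times U(q)$, with $p\leq q$. It has dimension $pq$, and
its metric $g_X$ has scalar curvature $2pq(p+q)$. Let $Z_{p,q}(k,t)$ be the heat
trace of $\nabla^*\nabla$ on $\Oo(k)\to X_{p,q}$, and put
$$\Theta_l(k,t)=\sum_{s\in\frac{|k|+1}2+\N}s^{2l+1}e^{-2ts^2}.$$

\begin{lemma}\label{lem:grass}
If $q-p$ is even, then $Z_{p,q}$, as a function on $\Z\times(0,\infty)$, is a
polynomial with constant coefficients in
$$|k|,\quad e^{t/2},\quad e^{tk^2/2},\quad\Theta_0,\ \dots,\ \Theta_{p+q-2}\,.$$
\end{lemma}

\begin{proof}
By complex conjugation we may assume $k\geq0$. By the Cartan-Helgason theorem for
line bundles~\cite{schl}, the $L^2$ sections of $\Oo(k)$ form, up to duality, the
sum of the irreducible representations of $U(p+q)$ with highest weights
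$$(k+j_1,\dots,k+j_p,\,0,\dots,0,\,-j_p,\dots,-j_1),\qquad
j_1\geq\dots\geq j_p\geq0,$$
each occurring once. Put $\varrho_i=(p+q+1)/2-i$, and put
$s_i=j_i+k/2+\varrho_i$ for $i\leq p$. After adding $\varrho$, the entries of the
highest weight are the numbers $k/2\pm s_i$ together with the elements of
$$H=\big\{\epsilon\in\tfrac12+\Z:\ |\epsilon|<(q-p)/2\big\}.$$
The $s_i$ range over all strictly decreasing sequences in $(k+q-p+1)/2+\N$. By
Weyl's formula, the dimension of the representation is a constant depending only
on $p$ and $q$, times
\begin{equation}\label{weyl}
\prod_{i<i'}(s_i^2-s_{i'}^2)^2\ \prod_{i=1}^p\Big(s_i\prod_{\epsilon\in H}
\big(s_i^2-(k/2+\epsilon)^2\big)\Big).
\end{equation}

The metric $g_X$ is the one induced by the form $-\operatorname{tr}(\zeta\zeta')$
on the Lie algebra, since in that metric a line has area $2\pi$. So
$\nabla^*\nabla$ is the Casimir operator of $U(p+q)$ minus the Casimir eigenvalue
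$pk^2$ of the inducing character. Its eigenvalue on the representation above is
$$2\sum_{i=1}^p s_i^2-\frac{pk^2}2-2\sum_{i=1}^p\varrho_i^2\,,$$
and $2\sum\varrho_i^2\in\frac12\N$.

The expression~(\ref{weyl}) is symmetric in the $s_i$. It vanishes when two of
them coincide, and when one of them equals $k/2+\epsilon$ with $0<\epsilon\in H$.
After dividing by $p!$, we may therefore let the $s_i$ range independently over
$(k+1)/2+\N$. Expand~(\ref{weyl}) into monomials
$k^{l_0}\prod s_i^{2l_i+1}$, in which $l_i\leq2(p-1)+(q-p)$ for $i\geq1$. The sum
of such a monomial against $e^{-2t\sum s_i^2}$ is $k^{l_0}\prod\Theta_{l_i}$.
\end{proof}

\begin{theorem}\label{th:full}
There is $c>0$ such that, for every sufficiently large $n$, there are at least
$2^{cn}$ simply connected projective manifolds of dimension $n$, with K\"ahler
metrics of constant scalar curvature, that have the same Laplace spectrum on
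functions and pairwise non-isomorphic real cohomology rings.
\end{theorem}

\begin{proof}
We use the general setting. As bricks we take the $X_{p,q}$ with $p<q\leq N$ odd
primes. Their dimensions $pq$ are distinct. By Chebyshev's estimate their number
is at least a constant times $N^2/\log^2N$, so we can fix $N$ such that it exceeds
$2N+4$.

By Lemma~\ref{lem:grass}, their heat traces are obtained by substituting the same
$2N+2$ functions into certain non-zero polynomials. Apply Lemma~\ref{lem:relation}
to these polynomials, with $\delta=2N+2$ and with $W$ recording dimension and
scalar curvature. After substitution we get distinct blocks $B_1,\dots,B_d$, of
equal dimension and equal scalar curvature, whose heat traces satisfy one linear
relation for all $k$ and $t$. So the functions $\mu_{B_1},\dots,\mu_{B_d}$ are
linearly dependent. By Theorem~\ref{th:criterion}(b) and~(\ref{count}), it only
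remains to choose $b$ and a $\Ga$-invariant $u$ for which~(\ref{scalar}) is
constant.

This is a standard perturbation argument (compare~\cite{acgt}). Put
$\varepsilon=1/b$, so that $\ell_j=1+\varepsilon\langle a_j,x\rangle$. In terms
of the toric metric on $\CP^{D-1}$, with scalar curvature $S$, Laplacian $\Delta$
and moment map $x$ onto $Q$, formula~(\ref{scalar}) reads
\begin{equation}\label{perturb}
S+\frac1w\Big(2\Delta w+\sum_{k,l}U^{kl}\,\p_k\p_lw\Big)
+\varepsilon\sum_j\frac{\Scal(g_{X_j})}{\ell_j}\,.
\end{equation}
Here the $U^{kl}$ are the inner products of the vector fields generating $\T$.
The blocks have equal dimensions and scalar curvatures, so this expression is
independent of the filling and is $\Ga$-equivariant.

Regard~(\ref{perturb}) as a function of $\varepsilon$ and of a K\"ahler potential
relative to the Fubini-Study metric. Near the origin it is a smooth map
$\R\times C^{4,1/2}/\R\to C^{0,1/2}/\R$, where we use H\"older spaces of
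$\T\rtimes\Ga$-invariant functions. At $\varepsilon=0$ it is the scalar
curvature. Its derivative in the potential at the origin is therefore a non-zero
multiple of the Lichnerowicz operator, which is elliptic and self-adjoint. The
kernel of this operator on $\T$-invariant functions consists of the affine
functions of $x$. Since $\Ga$ is transitive on the coordinates, only the
constants among them are $\Ga$-invariant. So the derivative is an isomorphism.

By the implicit function theorem and elliptic regularity, for every large $b$
there is a smooth $\T\rtimes\Ga$-invariant K\"ahler metric on $\CP^{D-1}$ for
which~(\ref{perturb}) is constant. Its potential on $Q$ is unique up to affine
functions, so the average of that potential over $\Ga$ is the required $u$.
\end{proof}

\subsection{What remains open}\label{ssec:open}

The relations given by Lemma~\ref{lem:relation} are not explicit, and the
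dimensions in~(\ref{dimension}) are very large. Our argument says nothing about
polygons, and it leaves the question:
\begin{center}
{\it what is the least dimension in which a Delzant polytope cannot be heard?}
\end{center}

The isospectral polytopes of Theorem~\ref{th:polytopes} are all combinatorially
equivalent to one product of simplices. We do not know whether the spectrum
determines the face lattice of a Delzant polytope.

Finally, the proof of Theorem~\ref{th:full} needs Grassmannians of higher rank.
So the variant of Abreu's question considered in~\cite{dgs1} is not settled here:
\begin{center}
{\it does the spectrum of a toric K\"ahler metric on all functions determine $P$?}
\end{center}

\appendix

\section{Proof of Proposition~\ref{prop:rings}}

The idea is to recover the vectors $a_j$ from the ring~(\ref{ring}), up to
scaling, adding constants and permuting the slots. We first record that
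\begin{equation}\label{few}
\text{each $a_j$ has at most $(n_j+1)/2$ distinct entries.}
\end{equation}
Indeed, the vector of a brick has two distinct entries, and $n_j\geq3$. A marker
has $d+2$ distinct entries, and $\kappa>d(d+1)^2\geq2d+3$. A factor of type (3)
has $a_j=0$ and $n_j=1$.

Let $\bar a_j$ be $a_j$ minus the mean of its entries, and put
$c_i=\sum_j\bar a_{ij}h_j$. After adding a linear combination of the $h_j$ to
$\xi$, the ring~(\ref{ring}) becomes
$$A[\xi]\Big/\prod_{i\in I}(\xi-c_i),\qquad\sum_ic_i=0.$$
It is a free $A$-module with basis $1,\xi,\dots,\xi^{D-1}$. We use primes for the
objects attached to $\varphi'$. An isomorphism of cohomology rings restricts to
an isomorphism $F$ of the subrings generated by $H^2$. We analyse $F$ in three
steps.

\smallskip
\noindent{\bf Step 1: $F$ permutes the lines $\R h_j$.}
We have $h_j^{D-1}=0$, because $D\geq\kappa+2$. An element of $H^2$ with a
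non-zero $\xi$-coefficient has non-zero $(D-1)$-th power, as one sees by setting
all $h_j=0$. So $F$ maps the span of the $h_j$ onto the span of the $h'_j$.

Define the height of an element to be the largest exponent for which its power is
non-zero. The height of $\sum t_jh'_j$ is $\sum_{t_j\neq0}n'_j$. Every $h'_k$
occurs in at least one $F(h_j)$, and the heights of the $F(h_j)$ add up to
$\sum n_j=\sum n'_j$. So every $h'_k$ occurs in exactly one $F(h_j)$. Since $F$ is
invertible, after renumbering the factors of $\varphi'$ we have
$$F(h_j)=t_jh'_j,\qquad t_j\neq0,\qquad n'_j=n_j\,.$$

\smallskip
\noindent{\bf Step 2: one permutation of the slots matches all the vectors.}
Composing $F$ with an automorphism that multiplies $H^2$ by a scalar, we may
assume that $F(\xi)=\xi'+h$ with $h\in A'$. The polynomial
$\prod_i(\xi'+h-F(c_i))\in A'[\xi']$ is monic of degree $D$ and vanishes in the
quotient ring. So it equals $\prod_i(\xi'-c'_i)$. The coefficient of
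$\xi'^{\,D-1}$ gives $h=0$, and then Newton's identities give
$$\sum_iF(c_i)^k=\sum_i(c'_i)^k\quad\text{in }A',\qquad k\geq0.$$
Comparing the coefficients of $\prod(h'_j)^{k_j}$, we find that
$$\sum_{i\in I}\prod_j(t_j\bar a_{ij})^{k_j}=\sum_{i\in I}\prod_j(\bar a'_{ij})^{k_j}
\qquad\text{whenever }0\leq k_j\leq n_j\text{ for all }j.$$

Consider the two families of $D$ points $(t_j\bar a_{ij})_{j}$ and
$(\bar a'_{ij})_{j}$ in $\R^J$, indexed by $i\in I$. We have shown that every
polynomial of degree at most $n_j$ in the $j$-th variable, for each $j$, has the
same sum over both families. By~(\ref{few}), the $j$-th coordinate takes at most
$n_j+1$ values on their union. So, by Lagrange interpolation, every function on
the union is the restriction of such a polynomial. Hence the two families
coincide, with multiplicities. In other words, there is a permutation $\pi$ of
$I$ such that
\begin{equation}\label{match}
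\bar a'_j=t_j\,\pi(\bar a_j)\qquad\text{for all }j.
\end{equation}

\smallskip
\noindent{\bf Step 3: $\pi$ belongs to $\Ga$ and carries $\varphi$ to $\varphi'$.}
The factors of dimension $\kappa$ are exactly those of type (2).
By~(\ref{match}), $\pi$ takes each marker to a marker, up to an affine change of
its entries. The set of entries of any marker is $\{0,1,4,\dots,(d+1)^2\}$. Its
gaps are strictly increasing, so its only affine symmetry is the identity. Thus
$\pi$ takes markers to markers.

Write $\pi(a_{\rho,\mathrm{id}})=a_{\rho',\ga}$. By~(\ref{markers}), $\pi$ maps
row $\rho$ to row $\rho'$ by the even permutation $\ga$, and it maps row $\rho+1$
to row $\rho'+1$. This holds for every $\rho$, so $\pi\in\Ga$.

Since $D\geq3$, the vectors $\bar\ee_i$ are pairwise non-proportional.
So~(\ref{match}) matches the bricks in slot $i$ for $\varphi$ with the bricks in
slot $\pi(i)$ for $\varphi'$, preserving dimensions. A brick is determined by its
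dimension, and the blocks are distinct. Hence $\varphi'\circ\pi=\varphi$. As
$\pi\in\Ga$, the two sign sequences differ by a cyclic shift. \qed

\end{document}
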